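\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\into}{\hookrightarrow}
\newcommand{\wst}{\omega_{\mathrm{st}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Displacement energy and squeezing]{Displacement energy does not control symplectic squeezing}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every dimension $2n\geq4$ we exhibit a star-shaped open set of finite displacement energy that embeds symplectically into no cylinder, although its product with a plane does. We also construct compact sets of displacement energy zero that are almost as hard to squeeze as a ball containing them.
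\end{abstract}

\maketitle


\section{Introduction\label{intro}}

We write points of $\R^{2n}=\C^{n-1}\times\C$ as $(w,z)$ or $(w,x,y)$, where $z=x+\rmi y$, and we denote the standard symplectic form by $\wst$. According to Gromov \cite{grom85}, the ball $B(a)=\{\pi|w|^2+\pi|z|^2<a\}$ has a symplectic embedding into the cylinder $Z(b)=Z^{2n}(b)=\{\pi|z|^2<b\}$ only when $a\leq b$. For a subset $A\subset\R^{2n}$ and a symplectic $2n$-manifold $V$ without boundary, the notation $A\into V$ will mean that some open neighbourhood of $A$ embeds symplectically into $V$. The extent to which $A$ can be squeezed is measured by the {\bf cylindrical capacity}
\[
c_Z(A):=\inf\{a>0\,|\,A\into Z(a)\}\;.
\]

Hofer \cite{hofe90} introduced a dynamical measure of size. The {\bf displacement energy} of a compact set $A$ is
\[
e(A):=\inf\left\{\int_0^1\big(\max H_t-\min H_t\big)\,\rmd t\;\Big|\;\phi^1_H(A)\cap A=\emptyset\right\},
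\]
where $\phi_H^1$ is the time-one map of a compactly supported Hamiltonian $H$ on $\R^{2n}$. For a general set one takes the supremum over its compact subsets, as in \cite{chls07}.

If a symplectomorphism of $\R^{2n}$ maps $A$ into $Z(a)$, then $e(A)\leq a$. Symplectic embeddings of compact star-shaped domains extend to $\R^{2n}$, see \cite{ekho89,schl05}, so $e\leq c_Z$ on such domains. The Gromov width, the first Ekeland--Hofer capacity, the Hofer--Zehnder capacity and Viterbo's capacity are in turn bounded by $e$, see \cite{hofe90,hoze94,vite92} and the survey \cite{chls07}. Hence they can obstruct squeezing only for sets that are hard to displace. Displacement energy also accounts for the non-squeezing of the sphere $\partial B(a)$ in dimension $2n\geq4$, see \cite{swozil12}; a different proof is given in \cite{geizeh12}. Zehmisch and Ziltener \cite{zezi13} studied the resulting spherical capacity and compared it with other capacities. Their work is our starting point.

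This article concerns the converse implication. Can a set that is easy to displace be squeezed into a thin cylinder? For several classes of sets it can. The quantities $e$ and $c_Z$ agree on convex bodies in $\R^4$ by Abbondandolo, Edtmair and Kang \cite{aek24}. They agree up to a universal factor on centrally symmetric convex bodies by Gluskin and Ostrover \cite{glos16}. Guggisberg and Ziltener \cite{guzi24} pass from displacement to squeezing for bounded countably $n$-rectifiable sets of vanishing $n$-dimensional measure. Hermann's star-shaped domains \cite{herm98} have small Gromov width and large cylindrical capacity, but their displacement energy is large as well. The closest predecessor of our results is due to Hamenst\"adt \cite{hame02}, who constructed a bounded star-shaped open set in $\R^4$ whose cylindrical capacity is strictly greater than its displacement energy. As far as we know, it has remained open whether $c_Z$ is bounded in terms of $e$, and whether $e=0$ implies $c_Z=0$.

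Both statements fail in every dimension $2n\geq4$. Consider the {\bf slit cone}
\[
U:=\big\{|x|,|y|<\max(1,|w|)\big\}\setminus\bigcup_{j=0}^{\infty}S_j\;,
\qquad
S_j:=\big\{|w|\geq2^j,\ x\in4^{-j}|w|\,\Z\big\}\;.
\]
The slits $S_j$ form a locally finite family of closed sets, and dilations by factors $\geq1$ map each of them into itself. Therefore $U$ is open and star-shaped with respect to the origin.

\begin{thm}
\label{star}
Let $2n\geq4$. The slit cone satisfies $e(U)\leq8$, but it does not embed symplectically into $Z(a)$ for any $a>0$.
\end{thm}

\begin{cor}
\label{smooth}
Let $2n\geq4$ and $a>0$. There is a compact star-shaped domain $X\subset\R^{2n}$, with smooth boundary transverse to the radial vector field, such that $e(X)\leq1$ and $c_Z(X)\geq a$.
\end{cor}

In particular, on star-shaped domains the cylindrical capacity is not bounded by a multiple of any of the capacities listed above. Theorem \ref{star} and Corollary \ref{smooth} are proved in Section \ref{cone}, using energy estimates from Section \ref{shear}.

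Without star-shapedness the energy can be made zero, with almost no loss of rigidity. We call an open set $W\subset\C^{n-1}\times\C$ a {\bf Hartogs set} if $(w,z)\in W$ implies $(w,\zeta z)\in W$ for all complex $\zeta$ with $|\zeta|\leq1$. Balls, symplectic ellipsoids, polydiscs and all other complete Reinhardt domains are examples.

\begin{thm}
\label{zero}
Let $2n\geq4$, let $W\subset\R^{2n}$ be a Hartogs set, and let $X\subset W$ be compact. There is a compact set $K\subset W$ with $e(K)=0$ such that
\[
K\into V\quad\Longrightarrow\quad X\into V
\]
for every symplectic $2n$-manifold $V$ with $H_{2n-2}(V;\R)=0$.
\end{thm}

So every obstruction to embedding $X$ into a contractible target is already carried by a set of energy zero. For $W=B(1)$ and $X=\overline{B(a)}$, Gromov's theorem gives:

\begin{cor}
\label{zerocor}
If $2n\geq4$ and $0<a<1$, then $B(1)$ contains a compact set $K$ with $e(K)=0$ and $c_Z(K)\geq a$.
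\end{cor}

The range of $a$ is optimal, because compact subsets of $B(1)$ have $c_Z<1$. Section \ref{energyzero} contains the proof of Theorem \ref{zero}.

The ball remains non-squeezable after multiplication with a plane. In Section \ref{stab} we show that our examples do not.

\begin{thm}
\label{stable}
The slit cone satisfies $U\times\R^2\into Z^{2n+2}(a)$ for every $a>8$. The set $K$ in Theorem \ref{zero} can be chosen such that $K\times\R^2\into Z^{2n+2}(a)$ for every $a>0$.
\end{thm}

Consequently, neither Theorem \ref{star} nor Corollary \ref{zerocor} can be detected by an embedding obstruction that persists under stabilization.


\section{Displacement by shearing\label{shear}}

All our energy estimates come from one type of flow. Hamiltonian vector fields are defined by $i_{X_H}\wst=-\rmd H$, so that $\dot x=-\partial_yH$ and $\dot y=\partial_xH$.

Let $s\co\C^{n-1}\to[0,\infty)$ be smooth and proper, let $D\subset[0,\infty)\times\R$ be relatively open, and let $g\co D\to[0,b]$ be smooth. We call the function
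\[
H(w,x,y)=g\big(s(w),x\big)\qquad\text{on}\qquad\Omega=\big\{(s(w),x)\in D\big\}\subset\R^{2n}
\]
a {\bf shear Hamiltonian of size} $b$. With it we associate the open set
\[
A_H:=\big\{(w,x,y)\in\Omega\,\big|\,2|y|<\partial_xH(w,x,y)\big\}\;.
\]

\begin{lem}
\label{flow}
The flow $\phi^t$ of a shear Hamiltonian $H$ of size $b$ exists on $\Omega$ for all times, and $\phi^t(A_H)\cap A_H=\emptyset$ whenever $|t|\geq1$. Moreover, $e(A_H)\leq b$.
\end{lem}

\begin{proof}
The functions $s$ and $x$ Poisson commute, so both are preserved by the flow, and so is $\partial_xH$. The coordinate $y$ changes by $t\,\partial_xH$ in time $t$. Since the level sets of $s$ are compact, the flow is complete. For $|t|\geq1$ the change in $y$ destroys the inequality that defines $A_H$. Given a compact set $A\subset A_H$, multiply $H$ by a cut-off function that has compact support in $\Omega$ and equals $1$ near $\bigcup_{t\in[0,1]}\phi^t(A)$. The product takes values in $[0,b]$ and displaces $A$.
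\end{proof}

Here and below, cut-off functions are smooth and take values in $[0,1]$.

\begin{prop}
\label{energyU}
For every $b>8$ there is a shear Hamiltonian $H$ of size $b$ with $U\subset A_H$. In particular, $e(U)\leq8$.
\end{prop}

\begin{proof}
Take $s=|w|^2$ and write $r=|w|$. Let $\Omega$ be the complement of the slits in $\{|x|<\max(1,r)\}$. Because $b>8$, the intervals
\[
I_{-1}=\big[0,\sqrt2\big)\qquad\text{and}\qquad I_j=\big(2^j,2^j\sqrt{b/2}\big),\quad j\geq0,
\]
form a locally finite open cover of $[0,\infty)$. On $\Omega\cap\{r\in I_j\}$ define
\[
H_{-1}=b\left(\frac12+\frac{x}{2\sqrt2}\right),
\qquad
H_j=b\left(\frac{4^jx}{r}-\left\lfloor\frac{4^jx}{r}\right\rfloor\right),\quad j\geq0\;.
\]
The discontinuities of the second formula lie in $S_j$. Hence each $H_j$ is smooth on its domain, and it takes values in $[0,b]$. We have $\partial_xH_{-1}>2\sqrt2$ and, for $j\geq0$, $\partial_xH_j=4^jb/r>2r$. In all cases $\partial_xH_j>2\max(1,r)$. Let $\chi_j(r)$ be a partition of unity subordinate to the $I_j$. Then $H=\sum_j\chi_j(r)H_j$ satisfies the same inequality, which gives $U\subset A_H$.
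\end{proof}

\begin{prop}
\label{energyK}
Let $s\co\C^{n-1}\to[0,\infty)$ be smooth and proper. Let $C\subset[0,\infty)\times\R$ be a compact set whose slices $C_t=\{x\,|\,(t,x)\in C\}$ are nowhere dense in $\R$. For every $b>0$ there is a shear Hamiltonian $H$ of size $b$ with
\[
\big\{(s(w),x)\in C,\ |y|\leq1\big\}\subset A_H\;.
\]
In particular, the set on the left has displacement energy zero.
\end{prop}

\begin{proof}
Fix $t\geq0$, and cover $C_t$ by finitely many disjoint open intervals $I$ of length less than $b/2$. Each set $C_t\cap I$ is compact. Multiply the increasing affine bijection $I\to(0,b)$ by a cut-off function that has compact support in $I$ and equals $1$ near $C_t\cap I$. The sum of these products is a smooth function $g_t\co\R\to[0,b]$ with $g_t'>2$ on $C_t$. By compactness of $C$, the inequality $g_t'>2$ also holds on $C_{t'}$ for all $t'$ near $t$. A partition of unity in the variable $t$ now yields a smooth function $g\co[0,\infty)\times\R\to[0,b]$ with $\partial_xg>2$ on $C$.
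\end{proof}


\section{Non-squeezing of the slit cone\label{cone}}

We turn to the lower bound in Theorem \ref{star}. The slits divide $U$ into channels whose cross-sections in the $z$-plane have area comparable to $1$. Each time $|w|$ doubles, every channel splits into four, so the channels form a tree. An embedding into a cylinder allows us to move a holomorphic sphere of fixed area from the root of this tree to the outside. A sphere that passes a branching has to enter all four branches. We will see that at some moment it must cross many channels at once, and its area does not permit this.

Paths of holomorphic curves are familiar from the camel theorem \cite{mctr93}. The counting below is a version of the pebbling bound for trees \cite{pahe70}. Trees were used in a similar spirit by Frankel and Katz \cite{frka93} to force long curves in homotopies on Riemannian discs.

The first lemma collects what we need from Gromov's proof of non-squeezing.

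\begin{lem}
\label{path}
Let $2n\geq4$, let $N\subset\R^{2n}$ be compact with $N\into Z(a)$, and let $p\in N$. Then a neighbourhood of $N$ can be identified symplectically with an open subset of a closed symplectic manifold $M$ with the following property. There are a compatible almost complex structure $J$ on $M$ that equals $\rmi$ on $N$ and a continuous path of $J$-holomorphic maps $u_t\co S^2\to M$, $t\in[0,1]$, of area $a$ such that
\[
p\in u_0(S^2)\qquad\text{and}\qquad u_1(S^2)\cap N=\emptyset\;.
\]
\end{lem}

\begin{proof}
Let $M=T^{2n-2}\times S^2$, where the sphere has area $a$ and the torus is the quotient of $\C^{n-1}$ by a large cubical lattice. If the lattice is large enough, then the given embedding identifies a neighbourhood of $N$ with an open subset of $M$, and the torus contains a closed Euclidean ball $B'$ of radius $\sqrt a$ such that $B'\times S^2$ is disjoint from $N$. Choose a compatible $J_0$ that equals $\rmi$ on $N$ and equals the product structure on $B'\times S^2$. By a $J$-sphere we mean a $J$-holomorphic sphere in the class of $\{*\}\times S^2$. This class generates $\pi_2(M)$, so $J$-spheres are simple and no bubbling occurs.

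Let $q\in M$ be a point above the centre of $B'$. Every $J_0$-sphere through $q$ lies in the $S^2$-fibre through $q$. Indeed, otherwise its projection to the torus would contain a non-constant proper holomorphic curve in the interior of $B'$ through the centre. By the monotonicity inequality such a curve has area at least $\pi a>a$. Gromov compactness now shows that, for $J$ sufficiently $C^{\infty}$-close to $J_0$, all $J$-spheres through $q$ are disjoint from $N$.

The symplectic form is exact near $N$, so every $J$-sphere has an injective point that is mapped to $M\setminus N$. Hence we can choose $J$ regular, arbitrarily close to $J_0$, and equal to $\rmi$ on $N$, see \cite[Sections 3.1 and 3.2]{mcsa12}. For regular $J$ the moduli space of $J$-spheres with one marked point is a closed $2n$-manifold, and its evaluation map to $M$ has odd degree, see \cite{grom85} and \cite[Section 9.3]{mcsa12}. On some connected component the degree is odd, so this component is mapped onto $M$. Join a preimage of $p$ to a preimage of $q$ in this component, and lift the path to parametrized spheres.
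\end{proof}

A {\bf cell of generation} $\nu\geq0$ is an interval $[l4^{-\nu},(l+1)4^{-\nu}]\subset[0,1]$ with $l\in\Z$.

\begin{lem}
\label{count}
If a union of at most $m$ cells is different from $[0,1]$, then its complement in $[0,1]$ has length at least $4^{-m}$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Each of the given cells lies in one of the four cells of generation $1$. If one of these quarters contains none of them, then the complement has length at least $1/4$. Otherwise every quarter contains fewer than $m$ of them. Some quarter is not covered by the cells it contains, and we apply the induction hypothesis to this quarter after rescaling.
\end{proof}

\begin{prop}
\label{quant}
Let $2n\geq4$ and let $m$ be a positive integer. There is a compact subset $P'$ of $U\cap\{|w|<2^{11m+3}\}$ such that no neighbourhood of $P'$ embeds symplectically into $Z(m/8)$.
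\end{prop}

\begin{proof}
Set
\[
a=\frac m8\;,\qquad h=2m\;,\qquad\delta=4^{-h-1}\;,\qquad k=9m+2\;,\qquad L=2^k\;.
\]
Since $\pi(L-1)>L\geq m2^{8m+3}$ and $\delta^2/4=2^{-8m-6}$, we have
\begin{equation}
\label{many}
(L-1)\,\frac{\pi\delta^2}{4}>a\;.
\end{equation}

\smallskip
\noindent\emph{Step 1: Straightening the slits.}
Choose a smooth function $\mu$ on $[0,\infty)$ that is constant near $0$, takes values in $[\frac12,1]$ on $[0,1]$, and satisfies $\mu(r)=r$ for $r\geq1$. Put $\lambda=4^{-k}\mu(|w|)$. The flow of the Hamiltonian $-xy\log\lambda$ preserves $|w|$ and $xy$. Its time-one map is a symplectomorphism of $\R^{2n}$ of the form
\[
\Lambda(w,x,y)=\big(\rme^{\rmi\alpha}w,\lambda x,y/\lambda\big)
\]
with a real function $\alpha$. A point with $|w|<1$ belongs to $\Lambda^{-1}(U)$ if and only if $|x|<1/\lambda$ and $|y|<\lambda$. For $|w|\geq1$ the conditions are
\[
|x|<4^k,\qquad|y|<4^{-k}|w|^2,\qquad x\notin4^{k-j}\Z\quad\text{whenever }1\leq2^j\leq|w|\;.
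\]
Thus $\Lambda^{-1}(U)$ contains the sets
\begin{align*}
Y_{-1}&=\big\{|w|<2L,\ x\in(0,1),\ |y|<\tfrac12\,4^{-k}\big\}\;,\\
Y_{\nu}&=\big\{2^{\nu}L\leq|w|<2^{\nu+1}L,\ x\in(0,1)\setminus4^{-\nu}\Z,\ |y|<4^{\nu}\big\}\;,\qquad\nu\geq0\;.
\end{align*}

\smallskip
\noindent\emph{Step 2: Gates and tubes.}
From now on all generations $\nu$ satisfy $0\leq\nu\leq h$. Let $R_{\nu}$ be the set of integers strictly between $2^{\nu}L$ and $2^{\nu+1}L$. It has at least $L-1$ elements. For $\rho\in R_{\nu}$ define the {\bf gate}
\[
G_{\rho}=\{|w|=\rho\}\times F_{\nu}\;,
\]
where
\[
F_{\nu}=\big\{x+\rmi y\,\big|\,x\in[0,1],\ \dist(x,4^{-\nu}\Z)\geq\delta,\ |y|\leq\tfrac12\,4^{\nu}\big\}\;.
\]
The closed $\delta/2$-neighbourhood of $G_{\rho}$ lies in $Y_{\nu}$. For different $\rho$ these neighbourhoods are disjoint.

To a cell $I$ of generation $\nu$ we assign the open rectangle
\[
Q_I=\big\{x+\rmi y\,\big|\,x\in I,\ \dist(x,\partial I)>\delta,\ |y|<c_{\nu}\big\}\;,
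\]
where $c_0=4^{-k-1}$ and $c_{\nu}=4^{\nu}/8$ for $\nu\geq1$. It is contained in $F_{\nu}$. If $\nu\geq1$, then it is also contained in $F_{\nu-1}$, and its area is
\begin{equation}
\label{area}
(4^{-\nu}-2\delta)\,2c_{\nu}\geq\tfrac18\;.
\end{equation}
Given radii $\rho_{\nu}\in R_{\nu}$ for $\nu=0,\ldots,h$, put $\rho_{-1}=-1$ and define the {\bf tube}
\[
T_I=\{\rho_{\nu-1}<|w|<\rho_{\nu}\}\times Q_I\;.
\]
For a fixed choice of radii the tubes are pairwise disjoint. The closure of $T_I$ lies in $Y_{\nu-1}\cup Y_{\nu}$. The root tube $T_{[0,1]}$ contains the point $p=(0,\frac12)\in\C^{n-1}\times\C$.

Let $P$ be the union of the closed $\delta/2$-neighbourhoods of all gates and the closures of all tubes, for all of the finitely many choices of radii. Then $P':=\Lambda(P)$ is a compact subset of $U$ on which $|w|<2^{h+1}L=2^{11m+3}$.

Suppose that $P'\into Z(a)$. Then $N\into Z(a)$ for a compact neighbourhood $N$ of $P$. We apply Lemma \ref{path} to $N$ and $p$ and obtain $M$, $J$ and $u_t$. In the next two steps $u$ denotes any one of the spheres $u_t$.

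\smallskip
\noindent\emph{Step 3: A sphere meets few tubes.}
Call a radius $\rho$ {\bf free} if $u$ misses $G_{\rho}$. If $u$ passes through a point of $G_{\rho}$, then by monotonicity it has area at least $\pi\delta^2/4$ in the $\delta/2$-ball about this point. In view of \eqref{many}, each $R_{\nu}$ contains a free radius.

Form the tubes with any choice of free radii $\rho_0,\ldots,\rho_h$, and suppose that $u$ meets $T_I$. The holomorphic function
\[
f=z\circ u\co u^{-1}(T_I)\longrightarrow Q_I
\]
is proper, because the ends $\{|w|=\rho_{\nu-1}\}\times Q_I$ and $\{|w|=\rho_{\nu}\}\times Q_I$ of the tube are empty or lie in gates that $u$ misses. If $f$ were constant on a component of its domain, this component would be compact and open in $S^2$. The whole sphere would then lie in $T_I\subset\C^n$, which is impossible. So $f$ is non-constant on every component. It is therefore both open and closed, and we conclude that
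\begin{equation}
\label{onto}
f\big(u^{-1}(T_I)\big)=Q_I\;.
\end{equation}
Since $w\circ u$ is holomorphic as well, the area of $u$ in $T_I$ is at least the area of $Q_I$. By \eqref{area}, the sphere $u$ meets at most $8a=m$ tubes of positive generation.

\smallskip
\noindent\emph{Step 4: A dichotomy.}
The cells of generation $h$ will be called {\bf leaves}. Let $z_{\ell}\in\R\subset\C$ be the midpoint of the leaf $\ell$. Its distance from $\partial\ell$ is $2\delta$, so $z_{\ell}\in Q_I$ for every cell $I\supset\ell$. For a free radius $\rho\in R_h$ we say that $\ell$ is {\bf hit at} $\rho$ if $u$ meets
\[
D_{\ell}(\rho)=\{|w|\leq\rho\}\times\{z_{\ell}\}\;.
\]
Form the tubes with free radii such that $\rho_h=\rho$. The set $D_{\ell}(\rho)$ is covered by the gates $G_{\rho_0},\ldots,G_{\rho_h}$ and the tubes $T_I$ with $I\supset\ell$. Together with \eqref{onto} this shows:
\begin{equation}
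\label{hit}
\text{$\ell$ is hit at $\rho$}\quad\Longleftrightarrow\quad\text{$u$ meets $T_I$ for some cell $I\supset\ell$}\;.
\end{equation}
If some leaf is not hit, then $u$ misses the root tube. In this case Step 3 and \eqref{hit} show that the union of the leaves that are hit is a union of at most $m$ cells. Lemma \ref{count} gives the following alternative:
\begin{equation}
\label{gap}
\text{the number of leaves not hit at $\rho$ is $0$ or at least $4^{h-m}=4^m$}\;.
\end{equation}

Call $u$ {\bf full} if all leaves are hit at $\rho$. We claim that this does not depend on the free radius $\rho\in R_h$. Let $\rho<\rho'$ be two such radii. A leaf that is hit at $\rho$ is hit at $\rho'$. Conversely, suppose that all leaves are hit at $\rho'$, and form the tubes with free radii such that $\rho_h=\rho'$. If $\ell$ is not hit at $\rho$, then $u$ meets
\[
\{\rho<|w|<\rho'\}\times\{z_{\ell}\}\subset T_{\ell}\;.
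\]
By Step 3 there are at most $m$ such leaves. Because $m<4^m$, it follows from \eqref{gap} that there are none. This proves the claim.

\smallskip
\noindent\emph{Step 5: Moving the sphere.}
Fix $t_0\in[0,1]$ and a radius $\rho\in R_h$ that is free for $u_{t_0}$. Since $G_{\rho}$ is compact, $\rho$ is free for $u_t$ if $t$ is near $t_0$. Likewise, if $u_{t_0}$ misses the compact set $D_{\ell}(\rho)$, then so does $u_t$.

Suppose instead that $u_{t_0}(\zeta)\in D_{\ell}(\rho)$. This point lies in one of the tubes $T_I$, $I\supset\ell$, formed for $u_{t_0}$ with $\rho_h=\rho$. For $t$ near $t_0$ the map $u_t$ sends a fixed small disc about $\zeta$ into $T_I$. On this disc the functions $z\circ u_t$ are holomorphic, and $z\circ u_{t_0}$ is non-constant by Step 3. By Hurwitz's theorem $z\circ u_t$ attains the value $z_{\ell}$ there for $t$ near $t_0$. Hence $u_t$ meets $D_{\ell}(\rho)$.

The set of leaves hit at $\rho$ is thus constant for $t$ near $t_0$. By Step 4, the set of all $t\in[0,1]$ for which $u_t$ is full is open and closed. The sphere $u_0$ meets the root tube, so it is full by \eqref{hit}. The sphere $u_1$ is disjoint from $N$, so it is not full. This contradiction proves the proposition.
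\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{star}}]
The energy bound is Proposition \ref{energyU}. An embedding of $U$ into $Z(a)$ would contradict Proposition \ref{quant} for $m\geq8a$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{smooth}}]
Take $P'$ from Proposition \ref{quant} with $m\geq64a$. For a unit vector $v\in\R^{2n}$ consider the numbers $t>0$ such that $tv\in U$ and $t'v\notin P'$ for all $t'\geq t$. They form a non-empty interval, and a number that works for $v$ works for all nearby unit vectors. A partition of unity therefore gives a smooth function $\tau$ on the unit sphere whose value at each $v$ lies in this interval. The domain $X'=\{tv\,|\,|v|=1,\ 0\leq t\leq\tau(v)\}$ satisfies $P'\subset X'\subset U$. Hence $e(X')\leq8$ and $c_Z(X')\geq8a$. Set $X=X'/\sqrt8$.
\end{proof}

\begin{rem}
Proposition \ref{quant} shows that $c_Z(U\cap\{|w|<R\})$ grows at least like a multiple of $\log R$. In the plane no such example exists, since both $e$ and $c_Z$ of a compact smooth star-shaped domain are equal to its area.
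\end{rem}


\section{Sets of energy zero\label{energyzero}}

For a ball, the set $K$ in Theorem \ref{zero} resembles a Cantor family of concentric spheres that have been slit open and attached to a common hypersurface. The spheres jointly carry almost all the area in the $z$-direction. We deform the symplectic form in a given neighbourhood of $K$ so as to transfer this area to a thin layer along the hypersurface. If cycles of codimension two bound in the target, then Moser's argument undoes the deformation. This is a form of inflation, cf.\ \cite{lamc96}. It may be compared with the helicity argument in \cite{zezi13}, which exploits that a cycle of codimension one bounds.

\begin{proof}[{\bf Proof of Theorem \ref{zero}}]
We may assume that $X$ is not empty.

\smallskip
\noindent\emph{Step 1: Passing to prisms.}
For $w\in\C^{n-1}$ consider the real numbers $t$ such that
\[
(w,z)\in X\ \Longrightarrow\ \pi|z|^2<t
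\qquad\text{and}\qquad
\pi|z|^2\leq t\ \Longrightarrow\ (w,z)\in W\;.
\]
They form a non-empty interval, which contains all negative numbers if $w$ is not in the projection of $X$. A number that works for $w$ works for all nearby points. Using a partition of unity we find a smooth function $\tau(w)$ with values in these intervals that equals $-|w|^2$ outside a compact set. Put $a=\max\tau>0$ and $s=a-\tau$. Then $s\co\C^{n-1}\to[0,\infty)$ is smooth and proper. For $b>0$ define
\[
W(b)=\big\{s(w)+\pi|z|^2<b\big\}\;,
\qquad
\Delta(b)=\big\{x\geq0,\ s(w)+x\leq b,\ 0\leq y\leq1\big\}\;.
\]
We have $X\subset W(a)$ and, by compactness, $W(a')\subset W$ for some $a'>a$. Fix numbers $a<b<b'<a'$.

The open disc $\{\pi|z|^2<a\}$ has a symplectic embedding $\psi$ into $(0,\infty)\times(0,1)$ whose first coordinate at $z$ is at most $\pi|z|^2+b-a$. This is the standard map that takes concentric circles to nested rounded rectangles, see \cite[Section 3.1]{schl05}. Hence
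\begin{equation}
\label{prism}
\id\times\psi\quad\text{embeds $W(a)$ symplectically into $\Delta(b)$}\;.
\end{equation}
In the other direction, choose $\theta\in(0,1)$ and $\varepsilon>0$ with $b'/\theta+\varepsilon<a'$. The map
\[
(x,y)\longmapsto\sqrt{(x/\theta+\varepsilon)/\pi}\;\rme^{2\pi\rmi\theta y}
\]
is a symplectic embedding of a neighbourhood of $[0,b']\times[0,1]$. Its restriction to this rectangle extends to a symplectomorphism $\psi'$ of the plane, and $\id\times\psi'$ maps $\Delta(b')$ into $W(a')\subset W$. It therefore suffices to find a set $K_0\subset\Delta(b')$ with the required properties and to put $K=(\id\times\psi')(K_0)$.

\smallskip
\noindent\emph{Step 2: The set.}
Let $E\subset[0,b']$ be a compact nowhere dense set of Lebesgue measure $|E|>b$, and define
\[
K_0=\big\{(w,x,y)\in\Delta(b')\,\big|\,x=0\ \text{ or }\ s(w)+x\in E\big\}\;.
\]
The image $C$ of $K_0$ under $(s,x)$ is compact, and its slices $C_t\subset\{0\}\cup(E-t)$ are nowhere dense. Proposition \ref{energyK} gives $e(K_0)=0$.

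\smallskip
\noindent\emph{Step 3: Deforming the symplectic form.}
Let $\varphi$ be a symplectic embedding of an open neighbourhood $O$ of $K_0$ into $(V,\omega)$. For $\eta>0$ let $K_{\eta}$ be the set of points that satisfy
\[
x\geq-\eta\;,\qquad s+x\leq b'+\eta\;,\qquad-\eta\leq y\leq1+\eta\;,
\]
and at least one of the conditions $x\leq0$ and $\dist(s+x,E)\leq\eta$. These compact sets decrease to $K_0$ as $\eta\to0$. Fix $\eta$ such that $K_{\eta}\subset O$.

We choose three cut-off functions on $\R$. The function $\gamma$ equals $1$ on $E$ and is supported in the $\eta$-neighbourhood of $E$. The function $\kappa$ is non-decreasing, vanishes on $(-\infty,-\eta]$ and equals $1$ on $[0,\infty)$. The function $\chi$ equals $1$ on $[0,1]$ and is supported in $[-\eta,1+\eta]$. Set
\[
\beta(t)=\frac{b}{|E|}\int_t^{\infty}\gamma(t')\,\rmd t'
\qquad\text{and}\qquad
f(w,x,y)=\beta\big(s(w)+x\big)\,\kappa(x)\,\chi(y)\;.
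\]
Then $\beta\geq0$, $-1<\beta'\leq0$ and $\beta(0)\geq b$, and $\beta$ vanishes on $[b'+\eta,\infty)$. The function $f$ has compact support and satisfies
\[
\partial_xf=(\beta'\kappa+\beta\kappa')\,\chi>-1\;.
\]
Thus $\Phi_t(w,x,y)=(w,x+tf,y)$ is a diffeomorphism of $\R^{2n}$ for each $t\in[0,1]$. We obtain symplectic forms $\Phi_t^*\wst=\wst+t\sigma$, where
\[
\sigma=\rmd f\wedge\rmd y=\chi\,\big(\beta'\kappa\,\rmd(s+x)+\beta\kappa'\,\rmd x\big)\wedge\rmd y\;.
\]
The derivative of $\chi$ does not occur here. The first term vanishes unless $s+x$ is $\eta$-close to $E$, and the second vanishes unless $-\eta\leq x\leq0$. So the closed form $\sigma$ is supported in $K_{\eta}\subset O$.

If $s(w)\leq b$ and $y\in[0,1]$, then the segment $\{w\}\times[-\eta,0]\times\{y\}$ lies in $K_{\eta}$. Its image under $\Phi_1$ is $\{w\}\times[-\eta,\beta(s(w))]\times\{y\}$, and
\[
\beta\big(s(w)\big)\geq\beta(0)-s(w)\geq b-s(w)\;.
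\]
Hence $\Delta(b)\subset\Phi_1(O)$. By \eqref{prism}, the map $\Phi_1^{-1}\circ(\id\times\psi)$ is a symplectic embedding of $W(a)$ into $(O,\wst+\sigma)$.

\smallskip
\noindent\emph{Step 4: Moser's argument.}
Extend $\varphi_*\sigma$ by zero to a closed form $\hat\sigma$ on $V$ with compact support. The forms $\omega_t=\omega+t\hat\sigma$, $t\in[0,1]$, are symplectic, and $W(a)$ embeds symplectically into $(V,\omega_1)$. Poincar\'e duality gives
\[
H^2_c(V;\R)\cong H_{2n-2}(V;\R)=0\;,
\]
so $\hat\sigma=\rmd\alpha$ for a $1$-form $\alpha$ with compact support. The vector fields $\xi_t$ defined by $i_{\xi_t}\omega_t=-\alpha$ are supported in a fixed compact set, and their flow pulls $\omega_t$ back to $\omega$. Therefore $(V,\omega_1)$ is symplectomorphic to $(V,\omega)$. Since $W(a)$ is a neighbourhood of $X$, we have $X\into V$.
\end{proof}

\begin{rem}
Some hypothesis on $V$ is needed. A small neighbourhood $V$ of $K$ has small displacement energy, so no large ball embeds into it. On the other hand, if $X=\overline{B(a)}$, then every contractible open neighbourhood of $K$ has Gromov width at least $a$. We do not know whether a compact star-shaped set of displacement energy zero can have positive cylindrical capacity.
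\end{rem}


\section{A stabilization result\label{stab}}

An additional plane can serve as the time and energy coordinates of a displacing flow. The proof below combines this suspension construction, which is used by Lalonde and McDuff \cite{lamc95}, with the idea of wrapping the additional factor many times. The latter goes back to Polterovich and Guth, see \cite{guth08}.

\begin{proof}[{\bf Proof of Theorem \ref{stable}}]
By Propositions \ref{energyU} and \ref{energyK} and the construction of $K$, it is enough to prove the following. If $H$ is a shear Hamiltonian of size $b$ and $\eta>0$, then $A_H\times\R^2$ embeds symplectically into $Z^{2n+2}(b+\eta)$.

The plane is symplectomorphic to the strip $\R\times(0,\eta)$ with the form $\rmd t\wedge\rmd v$, via the cotangent lift of a diffeomorphism $\R\to(0,\eta)$. Let $\phi^t$ be the flow of $H$, and define
\begin{align*}
\Psi\co A_H\times\R\times(0,\eta)&\longrightarrow\R^{2n}\times\R/\Z\times(0,b+\eta)\;,\\
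(p,t,v)&\longmapsto\big(\phi^t(p),[t],v+H(p)\big)\;.
\end{align*}
The map $(p,t)\mapsto\phi^t(p)$ pulls $\wst$ back to $\wst-\rmd t\wedge\rmd H$. Hence $\Psi$ preserves the form $\wst+\rmd t\wedge\rmd v$. If $\Psi(p,t,v)=\Psi(p',t',v')$, then $t-t'$ is an integer and $\phi^{t-t'}(p)=p'$. Lemma \ref{flow} forces $t=t'$, and then $p=p'$ and $v=v'$. So $\Psi$ is a symplectic embedding. Finally, the annulus $\R/\Z\times(0,b+\eta)$ is symplectomorphic to a punctured disc of area $b+\eta$.
\end{proof}

\begin{rem}
The domains constructed for Corollary \ref{smooth} lie in $U/\sqrt8$. They therefore satisfy $c_Z(X\times\R^2)\leq1$ and $c_Z(X)\geq a$. A single stabilization can thus reduce the cylindrical capacity of a smooth star-shaped domain by an arbitrarily large factor.
\end{rem}


\end{document}
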